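\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{RefTheorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ssminus}{\smallsetminus}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The homotopy groups of Hilbert schemes of points}
\author{Claude}
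\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth connected quasi-projective complex variety of any
dimension $d\geq 2$. We prove that, up to degree $n-2$, the homotopy groups
of the Hilbert scheme of $n$ points on $X$ are the connective $K$-homology
groups of $X$. Hence the integral cohomology of these Hilbert schemes
stabilizes, and the stable form of G\"ottsche's formula for the Betti numbers
holds in every dimension. For affine space we determine the kernel and the
image of the Kirwan map in a range of degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected quasi-projective complex variety of dimension
$d\geq 2$, and let $\Hilb^n(X)$ denote the Hilbert scheme of its subschemes of
length $n$, with the classical topology. For $X=\C^d$ this space is a
symplectic quotient. It is the reduction by $U(n)$ of the cone $M$ whose points
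consist of $d$ commuting $n\times n$ matrices and a vector in $\C^n$, and so
there is a Kirwan map
$$\kappa: H^*_{U(n)}(M;\Z)=\Z[c_1,\dots,c_n]\longrightarrow
H^*(\Hilb^n(\C^d);\Z).$$
Since $M$ is singular, neither Kirwan's surjectivity theorem \cite{K} nor the
method of Tolman and Weitsman for finding the kernel \cite{TW} applies as it
stands. This raises a question which makes sense for every $X$: Does the
cohomology of $\Hilb^n(X)$ in a fixed degree stabilize as $n$ grows, and what
is the limit?

For surfaces the rational answer is classical. There $\Hilb^n(X)$ is smooth
\cite{F}, and the formulas of Ellingsrud and Str\o mme \cite{ES} and of
G\"ottsche \cite{G} show that its $i$-th Betti number is constant for
$n\geq i$. For $d\geq 3$ and $n$ large, the Hilbert scheme has components of
excess dimension \cite{I}, and for $d\geq 16$ it satisfies a form of Murphy's
law \cite{J}. It is connected \cite{F}, its fundamental group was studied by
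Horrocks \cite{H}, and its class in the Grothendieck ring has been computed for
small $n$ \cite{GMMR}. The closest earlier result is due to Hoyois, Jelisiejew,
Nardin, Totaro and Yakerson \cite{HJNTY}, who let the dimension grow and keep
$n$ fixed. They prove that $\Hilb^n(\C^\infty)$ has the homotopy type of
$BU(n-1)$, and that $\Hilb^n(\C^d)$ has the same cohomology in degrees at most
$2d-2n+2$. This range is empty once $n>d+1$. To our knowledge it was not known,
even for $X=\C^3$, whether the higher Betti numbers of $\Hilb^n(X)$ stay
bounded as $n$ grows.

We answer the question in all dimensions, at the level of homotopy types. Let
$ku$ be the spectrum of connective complex $K$-theory, and let
$\Omega^\infty_0(ku\wedge X_+)$ be the base component of the infinite loop
space whose homotopy groups are $ku_i(X)$. A map is called {\em $k$-connected}
if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

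\medskip
{\bf Theorem 2.} {\em Let $X$ be a smooth connected quasi-projective complex
variety of dimension at least two. For every $n\geq 1$ there is an
$(n-1)$-connected map
$$\Hilb^n(X)\longrightarrow \Omega^\infty_0(ku\wedge X_+).$$
In particular, for $1\leq i\leq n-2$ we have
$\pi_i(\Hilb^n(X))\cong ku_i(X)$, the group $H^i(\Hilb^n(X);\Z)$ does not
depend on $n$, and its rank is the coefficient of $z^i$ in
$$\prod_{\substack{k,m\geq 0\\ (k,m)\neq(0,0)}}
\bigl(1-(-z)^{k+2m}\bigr)^{-(-1)^k b_k(X)}.$$}

This is an analogue of the Dold--Thom theorem \cite{DT}, by which the homotopy
groups of large symmetric products are the ordinary homology groups of $X$. For
$X=\C^2$ the connectivity cannot be raised by more than two.

We follow \cite{TW} in studying the Kirwan map by Morse theory. Tolman and Weitsman observe that a critical
set of the square of a moment map is also critical for a second function, with
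the same negative normal bundle; for a circle action the second function is the
moment map itself, up to sign. The kernel of the Kirwan map is then built out
of the Thom classes of these bundles. Our choice of function is similar. Instead of the
square of the moment map on $M$, we use the moment map of a circle action on a
Quot scheme. This scheme approximates the Borel construction of $M$, its minimum
is the Hilbert scheme, and it exists for every $X$. Crossing a critical level
gives an exact sequence
$$\cdots\to H^*_c(N)\to H^*(M_+)\to H^*(M_-)\to H^{*+1}_c(N)\to\cdots,$$
where $M_\pm$ are the sublevel sets and $N$ is the set of points which flow down
from the critical set.

In our situation $N$ is not a vector bundle. It is a family of vector spaces of
varying dimension over a singular base, and many of these have dimension one.
So there is no Thom isomorphism. What we prove in its place is that the compactly
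supported cohomology of the whole family vanishes below degree $n$, just as if
every critical set other than the minimum had index at least $n$. It remains to
identify the limit of the Quot schemes, and for this we use Segal's model of
$K$-homology \cite{S2}. That Quot schemes of large rank lead to $K$-homology was
shown by Walker \cite{W}.

Section 2 contains the local vanishing statement. In Section 3 we use it to treat
affine space (Theorem 1), where we obtain a better range, which also improves that
of \cite{HJNTY}. Section 4 collects what we need about configurations of points in
$X$, and Theorem 2 is proved in Section 5. In Section 6 we work out the case of
projective space, and find torsion in the homology of its Hilbert schemes.

\section{The key lemma}

We first fix a substitute for the Morse index. Varieties are reduced, and all the
finite-dimensional spaces below are locally compact semialgebraic sets. We say
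that $Y$ has {\bf index at least $k$} if $H^i_c(Y;A)=0$ for all $i<k$ and all
abelian groups $A$. It suffices to check this when $A$ is a field. Thus $\R^k$
has index $k$, and a half-open interval has infinite index. We use three rules.
\begin{enumerate}
\item[(I1)] If a closed subset of $Y$ and its complement have index at least $k$,
then so does $Y$.
\item[(I2)] If every fiber of a continuous map $Y\to B$ has index at least $k$,
then so does $Y$.
\item[(I3)] If $Y$ and $Y'$ have indices at least $k$ and $k'$, then $Y\times Y'$
has index at least $k+k'$.
\end{enumerate}
They follow from the long exact sequence, the Leray spectral sequence with compact
supports, and the K\"unneth formula. Rules (I1) and (I2) also hold for the
vanishing of $H^i_c$ with coefficients in a given local system on $Y$.

We combine them with a theorem of Rosenlicht \cite{R}, which by Noetherian
induction takes the following form. A variety with an action of a connected
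algebraic group has a finite filtration by closed invariant subsets, such that
each successive difference admits a morphism whose fibers are the orbits.

Let $\cO=\C[x,y_1,\dots,y_{d-1}]$, where $d\geq 2$, and let $\fm$ be the ideal of
the origin. In this section all modules of finite length are supported at the
origin. Let $H_j$ be the punctual Hilbert scheme, that is, the projective variety
of ideals $I\supset\fm^j$ of colength $j$. For a module $T$ of length $\ell$, let
$C_j(T)$ be the variety of quotients $\cO\oplus T\to F$ of length $j+\ell$ which
are injective on $T$. The kernel of such a quotient is the graph of a homomorphism
$I\to T$, where $\cO/I=F/T$. So $C_j(T)$ maps to $H_j$, and its fiber over $I$ is
the vector space $\Hom(I,T)$. Note that $C_j(0)=H_j$.

\begin{Lemma}\label{key}
If $T$ has length $\ell>0$, then $C_j(T)$ has index at least $j+\ell$.
\end{Lemma}

We will show that the cohomology of $C_j(T)$ in low degrees is carried by the
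subschemes which lie mostly on the $x$-axis, that this part does not depend on
$j$, and finally that the index tends to infinity with $j$. Put
$$J_m=(x^m,y_1,\dots,y_{d-1}).$$
For $I\in H_j$ let $t(I)\leq j$ be the largest $m$ with $I\subset J_m$. Thus
$I+(y_1,\dots,y_{d-1})=J_{t(I)}$. The next lemma extends to all dimensions a
property of the cells of Ellingsrud and Str\o mme.

\begin{Lemma}\label{cells}
Let $T$ have length $\ell\geq 0$, and let $Y\subset C_j(T)$ be the locus where
$t(I)=t$. Then $H^i_c(Y;\cL)=0$ for all $i<2(j-t+\ell)$ and every local system
$\cL$ of abelian groups on $Y$.
\end{Lemma}

\begin{proof}
Let $S=\C[y_1,\dots,y_{d-1}]$. A point of $Y$ is an $\cO$-module $F\supset T$ with
an element $v$ which generates $F/T$. Call two points equivalent if their modules
are isomorphic over $S$ by an isomorphism which is the identity on $T$. The frame
bundle of the vector bundle $F$ on $Y$ maps $GL_{j+\ell}$-equivariantly to the
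variety of $S$-module structures on $\C^{j+\ell}$ equipped with an embedding of
$T$. The equivalence classes come from the orbits in that variety. By Rosenlicht's
theorem, (I1) and (I2), it is enough to prove the vanishing on a single class $N$.

Fix the $S$-module $F\supset T$ of this class, and put
$\bar F=F/(T+\sum y_iF)$, a vector space of dimension $t$. Let
$E\subset\End_S(F)$ be the algebra of endomorphisms which preserve $T$ and act on
it as a polynomial in $x$. Those which vanish on $T$ form a two-sided ideal $\fa$.
Those which act on $T$ as $x$ form a coset $\Phi$ of $\fa$. Let $G$ be the group of
units in $1+\fa$, and let
$$P=\{(\phi,v)\in\Phi\times F\mid \phi \text{ is nilpotent, and $v$ generates }
\bar F\text{ under }\phi\}.$$
By Nakayama's lemma these are exactly the ways of making $F$ into a point of $Y$.
Hence $P\to N$ is a principal $G$-bundle.

The image of $\fa$ in the semisimple algebra $E/\rad E$ is a product
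$$\bar\fa=\End(V_1)\times\dots\times\End(V_c)$$
of some of its simple factors. Since $E/\fa$ is generated by the nilpotent element
$x$, there is at most one other factor; it is $\C$, and $\Phi$ maps to zero in it.
Every $V_s$ is a composition factor of the $E$-module $\bar F$. Indeed, lift the
unit of $\End(V_s)$ to an idempotent $e\in E$. Its image in $E/\fa$ is nilpotent,
so $e\in\fa$. If $e\bar F=0$, then $eF=e^2F\subset\sum y_i\,eF$, which gives $e=0$,
a contradiction. So if $\bar F$ has $p$ composition factors and
$w=\sum\dim V_s$, then
\begin{equation}\label{count}
p\geq c\qquad\text{and}\qquad t\geq w+(p-c).
\end{equation}

If $(\phi,v)\in P$, then $\phi$ is a single nilpotent Jordan block on $\bar F$, and
hence on each $V_s$. The elements of $\bar\fa$ with this property form one orbit of
$\prod GL(V_s)$, and $G$ maps onto this group with unipotent kernel
$1+(\fa\cap\rad E)$. Fix an element $\bar\phi$ of the orbit. Let
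$\Phi_0\subset\Phi$ and $P_0\subset P$ be the fibers over $\bar\phi$, and let
$G_0\subset G$ be its stabilizer. Then $P_0\to N$ is a principal $G_0$-bundle. The
set $\Phi_0$ is an affine space of nilpotent elements. The group $G_0$ has
dimension $\dim\Phi_0+w$ and is homotopy equivalent to $(S^1)^c$.

Choose a basis of $\bar F$, adapted to a composition series, in which $\bar\phi$
acts on each composition factor as a lower triangular Jordan block. Every
$\phi\in\Phi_0$ is strictly lower triangular in this basis. A vector generates
$\bar F$ under such a matrix exactly when its first coordinate and all the
subdiagonal entries of the matrix are nonzero. All but $p-1$ of these entries are
equal to $1$. So $P_0$ is the set where $p$ affine functions on the affine space
$\Phi_0\times F$ do not vanish. (This is also true if $t=p=0$.) Therefore $N$ is
smooth, of dimension $j+\ell-w$.

Moreover $P_0$ is the product of an affine space and a smooth affine variety of
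dimension at most $p$, so its homology with local coefficients vanishes above
degree $p$. Let $q$ be the largest degree with $H_q(N;\cL)\neq0$. The corner term
$E^2_{q,c}=H_q(N;\cL)$ survives in the Serre spectral sequence of $P_0\to N$, and
so $q\leq p-c$. By Poincar\'e duality, $H^i_c(N;\cL)=0$ for
$i<2(j+\ell-w)-(p-c)$. By \eqref{count} this bound is at least $2(j+\ell-t)$.
\end{proof}

Let $D_{m,k}(T)\subset C_{m+k}(T)$ be the closed subset where $I\subset J_m$. By
Lemma~\ref{cells} and (I1),
\begin{equation}\label{complement}
C_{m+k}(T)\ssminus D_{m,k}(T)\ \text{ has index at least }\ 2k+2\ell+2.
\end{equation}

\begin{Lemma}\label{stretch}
If $m,m'\geq k+\ell\geq1$, then $D_{m,k}(T)\cong D_{m',k}(T)$. When $T=0$, this
isomorphism identifies the vector bundles with fibers $J_m/I$ and $J_{m'}/I$.
\end{Lemma}

\begin{proof}
The variety $D_{m,k}(T)$ parametrizes the quotients of $J_m\oplus T$ of length
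$k+\ell$ which are injective on $T$. These are killed by $\fm^{k+\ell}$, so only
the module $J_m/\fm^{k+\ell}J_m$ matters. The ideal $J_m$ is generated by a regular
sequence. As a module it therefore has generators $e_0,\dots,e_{d-1}$ and the
Koszul relations $y_ie_0=x^me_i$ and $y_ie_{i'}=y_{i'}e_i$, for $i,i'\geq1$. If
$m\geq k+\ell$, these relations do not depend on $m$ modulo $\fm^{k+\ell}$.
\end{proof}

For the last step we use the orbits of a unipotent group, a device which goes back
to Horrocks \cite{H}. The point is that a large subscheme has either many equations
or a large orbit.

\begin{Lemma}\label{orbits}
For fixed $T\neq0$, the index of $C_j(T)$ tends to infinity with $j$.
\end{Lemma}

\begin{proof}
Let $b=\ell+1$, and let $\Gamma$ be the group of automorphisms of the algebra
$\cO/\fm^{j+b}$ which are the identity modulo $\fm^b$. It is unipotent. Since
$\fm^b$ kills $T$, it acts on $C_j(T)$ as well as on $H_j$. An orbit $\Gamma I$ in
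$H_j$ is an affine space, and $C_j(T)$ is a vector bundle over it. By Rosenlicht's
theorem, (I1) and (I2), it suffices to show that
$\dim\Gamma I+\dim\Hom(I,T)$ tends to infinity with $j$, uniformly in $I$. Let
$g=\dim I/\fm I$. Since $T$ contains a copy of $\cO/\fm$,
\begin{equation}\label{generators}
\dim\Hom(I,T)\geq g.
\end{equation}

Let $j\geq1$, and let $a$ be the largest integer with $I\subset\fm^a$. As $d\geq2$,
we have $j\geq a(a+1)/2$, and so $a\leq\sqrt{2j}$. Choose $f\in I$ and a constant
vector field $\partial$ with $(\partial^af)(0)\neq0$. By the Leibniz rule,
$I_s=I+\partial I+\dots+\partial^sI$ is an ideal, and $I_a=\cO$. For $s\geq1$ the
operator $\partial$ maps $I_s/I_{s-1}$ onto $I_{s+1}/I_s$. Hence
$j\leq a\dim I_1/I$.

The surjection $\partial:I\to I_1/I$ is $\cO$-linear. So $I_1/I$ is generated by
$g$ elements, and it is killed by the ideal
$\fc=\{h\in\cO\mid h\,\partial I\subset I\}$. It follows that
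$$g\cdot\dim\cO/\fc\ \geq\ j/a\ \geq\ \sqrt{j/2}.$$
On the other hand, the vector fields $h\partial$ with $h\in\fm^b$ lie in the Lie
algebra of $\Gamma$, and $h\partial$ preserves $I$ exactly when $h\in\fc$. Thus
$\dim\Gamma I\geq\dim\cO/\fc-\dim\cO/\fm^b$. Together with \eqref{generators}, this
gives
$$\dim\Gamma I+\dim\Hom(I,T)\ \geq\ 2(j/2)^{1/4}-\dim\cO/\fm^b.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
By Lemma~\ref{cells} the index is at least $2\ell$, which is enough if $j\leq\ell$.
Otherwise let $k=\lfloor(j-\ell)/2\rfloor$ and $m=j-k$, so that $m\geq k+\ell$. By
Lemma~\ref{orbits} there is an $m'\geq m$ for which $C_{m'+k}(T)$ has index at least
$2k+2\ell+1$. By \eqref{complement} and the long exact sequence, $D_{m',k}(T)$ has
index at least $2k+2\ell+1$. By Lemma~\ref{stretch} so does $D_{m,k}(T)$, and by
\eqref{complement} and (I1) so does $C_j(T)$. Finally, $2k+2\ell+1\geq j+\ell$.
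\end{proof}

\section{The simplest case: affine space}

Let $Q^r_n(X)$ be the Quot scheme of quotients of $\cO_X^r$ of length $n$. Thus
$Q^1_n(X)=\Hilb^n(X)$. Sending the last summand to zero embeds $Q^r_n(X)$ in
$Q^{r+1}_n(X)$. The support cycle defines a proper map
$\pi:Q^r_n(X)\to\Sym^nX$. For a subset $W\subset X$ we put
$Q^r_n(W)=\pi^{-1}(\Sym^nW)$ and $\Hilb^n(W)=Q^1_n(W)$. When $W$ is a point we write
$P^r_n$ for $Q^r_n(W)$, so that $P^1_n=H_n$.

Let the circle act on $Q^{r+1}_n(X)$ by scaling the first summand of
$\cO_X\oplus\cO_X^r$, as in \cite{B}. The fixed sets are
$\Hilb^{n-\ell}(X)\times Q^r_\ell(X)$, and the sets which flow down from them have
the following description, which is all that we shall use. For a quotient $F$, let
$T\subset F$ be the image of $\cO_X^r$. Let $N_\ell$ be the locus where $T$ has
length $\ell$. Then $N_0=\Hilb^n(X)$, and each union $N_0\cup\dots\cup N_\ell$ is
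closed. There is a morphism $N_\ell\to Q^r_\ell(X)$. Its fiber over $T$ consists of
the quotients of $\cO_X\oplus T$ of length $n$ which are injective on $T$. Inside
$P^{r+1}_n$, this fiber is $C_{n-\ell}(T)$.

\begin{Lemma}\label{punctual}
The spaces $P^r_n$ are simply connected. If $r\geq n$, the map $P^r_n\to BU(n)$
which classifies the tautological bundle is $(2r-2n+1)$-connected.
\end{Lemma}

\begin{proof}
Let $o\in H_n\subset P^r_n$ be the point $J_n$. It is the only point of $H_n$ with
$t(I)=n$. Apply Lemma~\ref{cells} to the other values of $t$, and to the fibers of
$N_\ell$ for $\ell\geq1$. We find that $H^i_c(P^r_n\ssminus\{o\};\cL)=0$ for $i=0,1$
and every local system $\cL$ on $P^r_n$. So $H^0(P^r_n;\cL)$ is the stalk of $\cL$
at $o$. Taking $\cL=\Z$ shows that $P^r_n$ is connected, and taking
$\cL=\Z[\pi_1]$ shows that $\pi_1$ is trivial.

Let $V$ be the cone of commuting nilpotent $d$-tuples of $n\times n$ matrices. Then
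$P^r_n$ is the quotient, by a free action of $GL_n$, of an open subset $\tilde P$ of
$V\times\Hom(\C^r,\C^n)$. This subset contains $V\times U$, where $U$ is the set of
surjective maps. The complement of $U$ has real codimension $2(r-n+1)$. By general
position in the second factor, the inclusion $V\times U\subset\tilde P$ is
$(2r-2n+1)$-connected. Since $V$ is a cone, the same is true of the inclusion of the
Grassmannian $U/GL_n$ in $P^r_n$. The claim follows, because the map from this
Grassmannian to $BU(n)$ is also $(2r-2n+1)$-connected.
\end{proof}

This is enough to settle the case of affine space.

\begin{Theorem}\label{affine}
Let $d\geq2$ and $n\geq1$. The map $\Hilb^n(\C^d)\to BU(n-1)$ which classifies the
vector bundle with fibers $H^0(\cO_Z)/\C$ is $\nu$-connected, where
$$\nu=\max\bigl(2\lfloor n/2\rfloor+1,\ 2d-1\bigr).$$
Hence in degrees less than $\nu$ the Kirwan map $\kappa$ is surjective, and its
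kernel is generated by $c_n$.
\end{Theorem}

\begin{Remark}
The range is the best possible when $n=2$, since $\Hilb^2(\C^d)$ is homotopy
equivalent to $\CP^{d-1}$. It is also the best possible when $d=2$ and $n\geq2$. In
that case $b_{2i}$ is the number of partitions of $i$ with at most $n-i$ parts
\cite{ES}, which is less than $b_{2i}(BU(n-1))$ for $i=\lfloor n/2\rfloor+1$. We do
not know the best range in general.
\end{Remark}

\begin{proof}
Dilation carries any compact subset of $\Hilb^n(\C^d)$ into a neighborhood which
deformation retracts to $H_n$, and it preserves $H_n$. So the inclusion of $H_n$ is a
homotopy equivalence; see \cite{T} for a general statement. By Lemma~\ref{punctual}
and Whitehead's theorem, it suffices to prove the corresponding statement for the
homology of $H_n$. We may assume that $n\geq2$.

Take $r$ very large, and consider cohomology with coefficients in a field $\bF$, in
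degrees much smaller than $r$. By Lemma~\ref{punctual}, both $P^r_n$ and
$P^{r+1}_n$ have cohomology $\bF[c_1,\dots,c_n]$. The open set
$N_n\subset P^{r+1}_n$ is the total space of the tautological bundle over $P^r_n$.
Under the Thom isomorphism, the map $H^*_c(N_n)\to H^*(P^{r+1}_n)$ is multiplication
by the Euler class $c_n$, which is not a zero divisor. So, as in the argument of
Atiyah and Bott \cite{AB}, the long exact sequence splits, and
$$H^*(P^{r+1}_n\ssminus N_n;\bF)=\bF[c_1,\dots,c_n]/(c_n).$$

The complement of $H_n$ in this compact space is $N_1\cup\dots\cup N_{n-1}$. Each
fiber $C_{n-\ell}(T)$ of one of these sets has index at least $n$, by
Lemma~\ref{key}. It also has index at least $2d$, by (I2) and \eqref{generators},
because an ideal of positive finite colength needs at least $d$ generators.
Therefore $\bF[c_1,\dots,c_{n-1}]\to H^i(H_n;\bF)$ is bijective for
$i<\max(n,2d)-1$, and injective for $i=\max(n,2d)-1$. As this holds for all fields,
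the map $H_n\to BU(n-1)$ is $(\max(n,2d)-1)$-connected.

To improve the bound $n-1$, let $k=\lfloor n/2\rfloor$ and $D=D_{n-k,k}(0)$. By
\eqref{complement}, the inclusion $D\subset H_n$ is bijective on integral homology
in degrees at most $2k$. By Lemma~\ref{stretch}, $D$ also embeds in $H_{n'}$ for
every $n'\geq n$, with the same property. The two tautological bundles have stably
isomorphic restrictions to $D$, since $\cO/I$ is an extension of a trivial bundle by
$J_m/I$. For large $n'$ we have just shown that $H_{n'}\to BU$ is bijective on
homology in degrees at most $2k$. So the same holds for $H_n\to BU$, and hence for
$H_n\to BU(n-1)$. Since $BU(n-1)$ has no homology in degree $2k+1$, the last map is
$(2k+1)$-connected.
\end{proof}

\section{Configurations of points and $K$-homology}

To pass from a point to all of $X$ we cut $X$ into cells. Arguments of this kind are
familiar in the study of homological stability; compare \cite{KM}. We need two
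standard facts.

\begin{RefTheorem}\label{smale}
{\em (Smale \cite{Sm})} A surjective semialgebraic map between compact connected
semialgebraic sets induces an isomorphism on $\pi_1$ if its fibers are simply
connected.
\end{RefTheorem}

\begin{Lemma}\label{hurewicz}
Let $Y'\subset Y$ be a pair of connected CW complexes with
$\pi_1(Y')\xrightarrow{\sim}\pi_1(Y)$. If $H^i(Y,Y';\cL)=0$ for all $i\leq k$ and all
local systems $\cL$, then the inclusion is $k$-connected.
\end{Lemma}

This is the relative Hurewicz theorem for the universal covers. When $Y$ is compact,
the groups in question are $H^i_c(Y\ssminus Y';\cL)$.

Let $W\subset X$ be a compact connected semialgebraic set, and let $\Sigma\subset W$
be finite and nonempty. Triangulate $W$ so that the points of $\Sigma$ are vertices.
Choose a spanning forest in the $1$-skeleton in which each tree contains exactly one
point of $\Sigma$. Then $W\ssminus\Sigma$ is the disjoint union of the following sets,
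which we call its {\bf cells}: the edges of the forest, each containing only its
endpoint farther from $\Sigma$, and the remaining open simplices of positive
dimension. List the first kind by distance from $\Sigma$, and then the second kind
by dimension. The union of $\Sigma$ with any initial segment of this list is closed.

The length of a sheaf along a closed set is upper semicontinuous, and Quot schemes
factor over disjoint supports. So $\Hilb^j(W)$ has a finite filtration by closed
sets whose successive differences are the products
\begin{equation}\label{product}
\prod_{x\in\Sigma}H_{j_x}\times\prod_{\text{cells }e}\Hilb^{j_e}(e),
\qquad \sum j_x+\sum j_e=j.
\end{equation}
Each of these lies over a contractible subset of $\Sym^jW$. We also note that $\pi$
is locally trivial over the set of cycles with given multiplicities, as one sees by
translating in holomorphic coordinates.

\begin{Lemma}\label{arcs}
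For every cell $e$, the space $\Hilb^j(e)$ has index at least $j$.
\end{Lemma}

\begin{proof}
Let $j\geq1$. Suppose first that $e$ is an arc, parametrized by an interval, and write
the support cycle as $s_1\leq\dots\leq s_j$. If the interval is half-open, fix the
differences $s_{i+1}-s_i$. The resulting fiber is the product of a compact space and
a half-open interval, so the index is infinite by (I2).

Now let $e$ be an open arc, parametrized by $(0,1)$. The claim is clear for $j=1$, and
we use induction on $j$. By (I2) we may fix $s_2=s$. This fiber is filtered by the
number $a\geq2$ of the $s_i$ which are at most $s$. The pieces are
$Y_a\times\Hilb^{j-a}((s,1))$, where $Y_a$ consists of the subschemes with cycle
$[u]+(a-1)[s]$ for some $u\in(0,s]$. By (I1) and (I3) it suffices to show that $Y_a$
has index at least $a$.

Choose $u_0\in(0,s)$. The part of $Y_a$ with $u\leq u_0$ is
$H_{a-1}\times(0,u_0]$, which has infinite index. The rest is $Y\ssminus Y'$, where
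$Y$ is the compact set with $u\geq u_0$, and $Y'\cong H_{a-1}$ is the fiber over
$u_0$. The fiber over $s$ is $H_a$. Its complement in $Y$ is
$H_{a-1}\times[u_0,s)$, so $H_a\to Y$ is an isomorphism on homology. The tautological
bundle gives a map $Y\to BU$. By Theorem~\ref{affine}, its restriction to $H_a$ is
$a$-connected, and its restriction to $Y'$ is $(a-1)$-connected. Hence
$H_i(Y,Y';\Z)=0$ for $i<a$, as required.

Finally, identify an open simplex of dimension $q\geq2$ with $\R^{q-1}\times(0,1)$.
The fibers of the map $\Hilb^j(e)\to\Sym^j\R^{q-1}$ are products of Hilbert schemes
of open arcs, of total length $j$. The claim follows from (I2) and (I3).
\end{proof}

We next recall Segal's model. Let $F^r_n(X)$ be the space of families
$(V_x)_{x\in X}$ of mutually orthogonal subspaces of $\C^r$ with $\sum\dim V_x=n$. It
is topologized as a quotient of the product of $X^n$ and the space of orthonormal
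$n$-frames, so that labels are added when points collide. Let
$F_n(X)=\bigcup_rF^r_n(X)$. Adding an orthogonal line at a base point $x_0$ gives maps
$F_n(X)\to F_{n+1}(X)$. Denote their homotopy colimit by $F_\infty(X)$.

\begin{RefTheorem}\label{segal}
{\em (Segal \cite{S1,S2})} Orthogonal direct sum makes $\coprod_nF_n(X)$ into an
$E_\infty$-space whose group completion is $\Omega^\infty(ku\wedge X_+)$.
\end{RefTheorem}

By the group completion theorem \cite{MS}, in the form proved in \cite{RW}, the
induced map $F_\infty(X)\to\Omega^\infty_0(ku\wedge X_+)$ is acyclic. It is therefore
a weak equivalence as soon as $\pi_1F_\infty(X)$ is abelian.

\begin{Proposition}\label{stable}
For $n\geq2$, the map $F_n(X)\to\Omega^\infty_0(ku\wedge X_+)$ is $n$-connected.
\end{Proposition}

\begin{proof}
The variety $X$ is an increasing union of compact connected semialgebraic sets
$W\ni x_0$, and every compact subset lies in one of them. The fibers of
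$F^r_n(W)\to\Sym^nW$ are complex flag manifolds. By Theorem~\ref{smale},
$$\pi_1F_n(W)=\pi_1\Sym^nW=H_1(W;\Z)\qquad\text{for } n\geq2.$$
So $\pi_1F_\infty(X)$ is abelian, and it is enough to show that
$F_n(W)\to F_{n+1}(W)$ is $n$-connected. We check the hypothesis of
Lemma~\ref{hurewicz}, noting that all local systems come from $\Sym^{n+1}W$.

Put $R_j(W)=F^j_j(W)$. This is a compact $U(j)$-space whose Borel construction is
$F_j(W)$. Decompose $W\ssminus\{x_0\}$ into cells. For every cell $e$, the space
$R_j(e)$ has index at least $j$. Indeed, if $e$ is a half-open edge and $j>0$, it is
the cone of positive semidefinite Hermitian matrices, which has infinite index. If
$e\cong\R^{q-1}\times\R$, the fibers of $R_j(e)\to R_j(\R^{q-1})$ are spaces of block
diagonal Hermitian matrices, of dimension at least $j$.

Filter $R_n(W)$ and $R_{n+1}(W)$ by the total dimensions $j_e$ of the labels on the
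cells, and put $j=\sum j_e\leq n+1$. The piece of $R_n(W)$ with given $j_e$ is
$$U(n)\times_{U(n-j)\times\prod U(j_e)}\prod_eR_{j_e}(e).$$
On these pieces the local system is constant, say with stalk $A$. So the contribution
of the given $j_e$ to $H^*(F_{n+1}(W),F_n(W);\cL)$ is
$$H^*\bigl(BU(n+1-j),BU(n-j);\Z\bigr)\otimes
H^*_{c,\,\prod U(j_e)}\Bigl(\prod_eR_{j_e}(e);A\Bigr),$$
where $BU(-1)$ is empty. This vanishes in degrees less than $2(n+1-j)+j$, which is at
least $n+1$.
\end{proof}

\section{The main theorem}

\begin{Theorem}\label{main}
Let $X$ be a smooth connected quasi-projective complex variety of dimension at least
two. For every $n\geq 1$ there is an $(n-1)$-connected map
$$\Hilb^n(X)\longrightarrow \Omega^\infty_0(ku\wedge X_+).$$
In particular, for $1\leq i\leq n-2$ we have $\pi_i(\Hilb^n(X))\cong ku_i(X)$, the
group $H^i(\Hilb^n(X);\Z)$ does not depend on $n$, and its rank is the coefficient of
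$z^i$ in
$$\prod_{\substack{k,m\geq 0\\ (k,m)\neq(0,0)}}
\bigl(1-(-z)^{k+2m}\bigr)^{-(-1)^k b_k(X)}.$$
\end{Theorem}

\begin{proof}
We may assume that $n\geq2$. A point $(V_x)$ of $F^r_n(X)$ defines a quotient
$\cO_X^r\to\bigoplus_xV_x\otimes\C_x$, by evaluation and orthogonal projection. This
embeds $F^r_n(X)$ in $Q^r_n(X)$ as a closed semialgebraic subset. We will show that
$$\Hilb^n(X)\subset Q^r_n(X)\ \text{ is $(n-1)$-connected for all } r,$$
and that
$$F^r_n(X)\subset Q^r_n(X)\ \text{ is $(2r-2n)$-connected for all } r>n.$$
Letting $r$ tend to infinity, we obtain an $(n-1)$-connected map
$\Hilb^n(X)\to F_n(X)$, well defined up to homotopy. Its composition with the map of
Proposition~\ref{stable} is the map we want.

As before, it suffices to prove both claims with $X$ replaced by a compact connected
semialgebraic subset $W$. The fibers of $Q^r_n(W)\to\Sym^nW$ are products of the
spaces $P^r_a$, which are simply connected by Lemma~\ref{punctual}. By
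Theorem~\ref{smale}, the spaces $\Hilb^n(W)$, $Q^r_n(W)$ and $F^r_n(W)$ all have the
fundamental group of $\Sym^nW$. So we can apply Lemma~\ref{hurewicz}, and need only
consider local systems $\cL$ pulled back from $\Sym^nW$.

For the first claim we must show that $H^i_c(N_\ell;\cL)=0$ for $i<n$ and
$\ell\geq1$, where $N_\ell$ is now taken inside $Q^r_n(W)$. By (I2) it is enough to do
so on the fiber over a point $T\in Q^{r-1}_\ell(W)$. This fiber consists of the
quotients of $\cO_X\oplus T$ of length $n$ which are supported in $W$ and injective on
$T$. Let $\Sigma$ be the support of $T$, and let $\ell_x>0$ be the length of the stalk
$T_x$ for $x\in\Sigma$. Decompose $W\ssminus\Sigma$ into cells. As in
\eqref{product}, the fiber is filtered by closed sets with successive differences
$$\prod_{x\in\Sigma}C_{j_x}(T_x)\times\prod_{\text{cells }e}\Hilb^{j_e}(e),
\qquad\sum j_x+\sum j_e=n-\ell.$$
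Here we have chosen coordinates at each point of $\Sigma$. The local system is constant
on each such product. By Lemmas~\ref{key} and \ref{arcs} and (I3), the product has
index at least
$$\sum_x(j_x+\ell_x)+\sum_ej_e=n.$$
The first claim now follows from (I1).

For the second claim, consider the fibers over a cycle $\sum a_x[x]$. The fiber of
$Q^r_n(W)$ is $\prod P^r_{a_x}$. By Lemma~\ref{punctual}, its map to $\prod BU(a_x)$
is $(2r-2n+1)$-connected. The fiber of $F^r_n(W)$ is a flag manifold. Its map to
$\prod BU(a_x)$ is also $(2r-2n+1)$-connected, because the homotopy fiber is the
Stiefel manifold $U(r)/U(r-n)$. So the inclusion of one fiber in the other is
$(2r-2n)$-connected, and its complement has index greater than $2r-2n$. The second
claim follows from (I2) and Lemma~\ref{hurewicz}.

It remains to compute the ranks. The rational cohomology of a connected infinite loop
space of finite type is the free graded commutative algebra on the dual of its rational
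homotopy groups. Since $ku_i(X)\otimes\Q=\bigoplus_{m\geq0}H_{i-2m}(X;\Q)$, there are
$b_k(X)$ generators of degree $k+2m$ for each pair $(k,m)\neq(0,0)$.
\end{proof}

\begin{Remark}({\bf Quot schemes})
The map of Theorem~\ref{main} factors through $Q^r_n(X)$, and the inclusion of the
Hilbert scheme in $Q^r_n(X)$ is $(n-1)$-connected. So the theorem also holds for
$Q^r_n(X)$, for every $r\geq1$.
\end{Remark}

\begin{Remark}({\bf Curves})
The hypothesis $d\geq2$ is essential, since $\Hilb^n(\C)=\C^n$ is contractible. It is
used in Lemma~\ref{orbits}, to ensure that the order of an ideal is small compared with
its colength.
\end{Remark}

\section{Example: projective spaces}

We close with the case $X=\CP^d$, $d\geq2$. Since $ku$ is complex oriented,
$ku\wedge\CP^d_+$ is the wedge of the spectra $\Sigma^{2k}ku$ for $0\leq k\leq d$. Let
$BU\langle2k\rangle=\Omega^\infty\Sigma^{2k}ku$ be the $(2k-1)$-connected cover of
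$BU$. Theorem~\ref{main} gives an $(n-1)$-connected map
\begin{equation}\label{projective}
\Hilb^n(\CP^d)\longrightarrow BU\times\prod_{k=1}^dBU\langle2k\rangle.
\end{equation}

\begin{Theorem}
For $1\leq i\leq n-2$, the group $\pi_i(\Hilb^n(\CP^d))$ vanishes if $i$ is odd, and is
free abelian of rank $\min(i/2,d)+1$ if $i$ is even. If $d\geq4$ and $n\geq17$, the
integral homology of $\Hilb^n(\CP^d)$ has $2$-torsion. In particular this Hilbert
scheme cannot be paved by affine spaces.
\end{Theorem}

\begin{proof}
The homotopy groups can be read off from \eqref{projective}. If $d\geq4$, the target
has the factor $BU\langle8\rangle$. This space is $7$-connected, so
$H_{15}(BU\langle8\rangle;\bF_2)=H_7(ku;\bF_2)$. The ring $H_*(ku;\bF_2)$ is a
polynomial ring on generators of degrees $2,6,7,15,31,\dots$
\cite[Part III, \S16]{A}, so this group is not zero. On the other hand, the rational
homology of the target lies in even degrees. If $n\geq17$, the map \eqref{projective}
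is an isomorphism on homology in degree $15$. So $H_{15}(\Hilb^n(\CP^d))$ vanishes
with coefficients in $\Q$ but not with coefficients in $\bF_2$, and there must be
$2$-torsion. A projective variety with an affine paving has torsion-free homology.
\end{proof}

By contrast, $\Hilb^n(\CP^2)$ has an affine paving for every $n$ \cite{ES}.

\begin{thebibliography}{HJNTY}

\bibitem[A]{A} J. F. Adams, {\em Stable homotopy and generalised homology},
University of Chicago Press, 1974.

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, The Yang--Mills equations over Riemann
surfaces, {\em Philos. Trans. Roy. Soc. London Ser. A} {\bf 308} (1983).

\bibitem[B]{B} E. Bifet, Sur les points fixes du sch\'ema
$\mathrm{Quot}_{\cO_X^r/X/k}$ sous l'action du tore $\mathbb G_{m,k}^r$,
{\em C. R. Acad. Sci. Paris} {\bf 309} (1989).

\bibitem[DT]{DT} A. Dold and R. Thom, Quasifaserungen und unendliche symmetrische
Produkte, {\em Ann. of Math.} {\bf 67} (1958).

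\bibitem[ES]{ES} G. Ellingsrud and S. A. Str\o mme, On the homology of the Hilbert
scheme of points in the plane, {\em Invent. Math.} {\bf 87} (1987).

\bibitem[F]{F} J. Fogarty, Algebraic families on an algebraic surface,
{\em Amer. J. Math.} {\bf 90} (1968).

\bibitem[G]{G} L. G\"ottsche, The Betti numbers of the Hilbert scheme of points on a
smooth projective surface, {\em Math. Ann.} {\bf 286} (1990).

\bibitem[GMMR]{GMMR} M. Graffeo, S. Monavari, R. Moschetti and A. T. Ricolfi, The
motive of the Hilbert scheme of points in all dimensions, preprint, 2024.

\bibitem[H]{H} G. Horrocks, Fixed point schemes of additive group actions,
{\em Topology} {\bf 8} (1969).

\bibitem[HJNTY]{HJNTY} M. Hoyois, J. Jelisiejew, D. Nardin, B. Totaro and
M. Yakerson, The Hilbert scheme of infinite affine space and algebraic $K$-theory,
arXiv:2002.11439.

\bibitem[I]{I} A. Iarrobino, Reducibility of the families of $0$-dimensional schemes
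on a variety, {\em Invent. Math.} {\bf 15} (1972).

\bibitem[J]{J} J. Jelisiejew, Pathologies on the Hilbert scheme of points,
{\em Invent. Math.} {\bf 220} (2020).

\bibitem[K]{K} F. Kirwan, {\em Cohomology of quotients in symplectic and algebraic
geometry}, Princeton University Press, 1984.

\bibitem[KM]{KM} A. Kupers and J. Miller, $E_n$-cell attachments and a local-to-global
principle for homological stability, {\em Math. Ann.} {\bf 370} (2018).

\bibitem[MS]{MS} D. McDuff and G. Segal, Homology fibrations and the
``group-completion'' theorem, {\em Invent. Math.} {\bf 31} (1976).

\bibitem[RW]{RW} O. Randal-Williams, `Group-completion', local coefficient systems and
perfection, {\em Q. J. Math.} {\bf 64} (2013).

\bibitem[R]{R} M. Rosenlicht, Some basic theorems on algebraic groups,
{\em Amer. J. Math.} {\bf 78} (1956).

\bibitem[S1]{S1} G. Segal, Categories and cohomology theories, {\em Topology}
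{\bf 13} (1974).

\bibitem[S2]{S2} G. Segal, $K$-homology theory and algebraic $K$-theory, in
{\em $K$-theory and operator algebras}, Lecture Notes in Math. {\bf 575}, Springer,
1977.

\bibitem[Sm]{Sm} S. Smale, A Vietoris mapping theorem for homotopy,
{\em Proc. Amer. Math. Soc.} {\bf 8} (1957).

\bibitem[TW]{TW} S. Tolman and J. Weitsman, The cohomology rings of abelian symplectic
quotients, arXiv preprint, July 1998.

\bibitem[T]{T} B. Totaro, Torus actions, Morse homology, and the Hilbert scheme of
points on affine space, {\em \'Epijournal G\'eom. Alg\'ebrique} {\bf 5} (2021).

\bibitem[W]{W} M. E. Walker, Semi-topological $K$-homology and Thomason's theorem,
{\em $K$-Theory} {\bf 26} (2002).

\end{thebibliography}

\end{document}
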